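\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}

\title{Exploration paths and the failure of conformal invariance\\ for minimal spanning trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the scaling limit of the planar minimal spanning tree in a
domain is not conformally invariant. In a square, or in any Jordan domain
whose boundary contains a horizontal segment, no subsequential limit of the
free or wired tree on $\Z^2$ is invariant under the conformal automorphisms
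of the domain. For the free tree, invariance fails already for the path
joining two boundary points. The proof compares tree paths with percolation
exploration paths, and exhibits two conformally equivalent events with
different boundary exponents.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Overview}

Give the edges of a finite connected graph independent uniform labels in
$[0,1]$. The {\bf minimal spanning tree} is the spanning tree with the
smallest sum of labels. On a planar lattice it is governed by percolation at
and near the critical point, and it has subsequential scaling limits as the
mesh tends to zero \cite{ABNW,Schramm}.

Whether these limits are conformally invariant is a question as old as their
construction. The uniform spanning tree is conformally invariant
\cite{LSWUST}, and so is the exploration tree of critical percolation on the
triangular lattice \cite{Sheffield}. For the minimal spanning tree, Wilson
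found numerically that invariance fails \cite{Wilson}. Garban, Pete and
Schramm constructed the limit for a version of the model on the triangular
lattice and proved that it is invariant under translations, rotations and
scalings. They conjectured that it is not conformally invariant \cite{GPS}.

The purpose of this paper is to prove the failure of conformal invariance in
domains with boundary. Precise definitions of the trees and their limits are
given in Sections \ref{s.trees} and \ref{s.limits}.

\begin{theorem}\label{t.tree}
Let $D$ be a bounded Jordan domain whose boundary contains a horizontal line
segment. Let $\T$ be any subsequential scaling limit of the minimal spanning
tree on $\delta\Z^2$ in $D$, with free or with wired boundary conditions.
Then some conformal automorphism of $D$ does not preserve the law of $\T$.
\end{theorem}

In particular, when $\partial D$ is $C^1$, the law of $\T$ differs from the
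scaling limit of the uniform spanning tree found in \cite{LSWUST}.

One path of the tree is enough to detect the failure. For distinct
$a,b\in\partial D$, let $\gamma_\delta(a,b)$ be the path in the free tree
between the vertices nearest to $a$ and $b$, viewed as a random compact set.

\begin{theorem}\label{t.path}
Let $D$ be as above. Suppose that, along some sequence $\delta\to0$, the law
of $\gamma_\delta(a,b)$ converges to a law $\mu_{a,b}$ for all distinct
$a,b\in\partial D$. Then there are $a$, $b$ and a conformal automorphism $f$
of $D$ such that $f_*\mu_{a,b}\ne\mu_{f(a),f(b)}$.
\end{theorem}

Thus there is no $\kappa$ for which these paths all converge to
$\mathrm{SLE}(\kappa)$. The statements about free trees also hold on the
triangular lattice (Section \ref{s.other}). Our argument needs a boundary,
and it does not decide whether the whole-plane limit is invariant under
$z\mapsto1/z$.

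Our approach resembles Sheffield's treatment of exploration trees
\cite{Sheffield}. There a spanning tree is translated into percolation
interfaces, and attention is restricted to the part of the tree attached to
the boundary. Conformal invariance of the whole ensemble is then reduced to
invariance of this part under maps that interchange two boundary points. We
apply a similar test to the minimal spanning tree. For a point $x$ on the flat
part of a free boundary, consider two events:
\begin{enumerate}
\item A tree path starts within $\epsilon$ of $x$, travels a macroscopic
distance, and ends within $\epsilon$ of $x$.
\item A tree path starts at a macroscopic distance from $x$, comes within
$\epsilon$ of $x$, and ends at a macroscopic distance.
\end{enumerate}
A conformal automorphism that interchanges $x$ with a distant boundary point
interchanges these events. By a pigeonhole argument, the first has probability
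at least of order $\epsilon$ on average over $x$. We show that the second has
probability $O(\epsilon^{1+\theta})$ for some $\theta>0$.

The reason is that in the second event the path cannot use labels much above
$1/2$ near $x$, so it provides two disjoint arms of nearly critical
percolation. By exploring one arm and reversing the colors beyond it, one
finds that two such arms have probability at most $\epsilon^{1-o(1)}$. The
path must in addition have no shortcut at any intermediate scale, and this
costs a further power of $\epsilon$.

\subsection{Outline}

Section \ref{s.discrete} defines the trees, lists the facts about
near-critical percolation that we quote, and recalls exploration paths.
Section \ref{s.arms} bounds the probability of two disjoint open arms at a
boundary point, at the critical parameter and slightly above it. Section
\ref{s.main} contains the main estimate, Theorem \ref{t.main}. Section
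\ref{s.symmetry} deduces Theorems \ref{t.tree} and \ref{t.path}, and Section
\ref{s.open} lists some open problems.

\subsection{Related work}

The description of the limiting tree in terms of near-critical percolation was
proposed by Camia, Fontes and Newman \cite{CFN} and established in \cite{GPS}.
In that description a conformal map multiplies the centered labels by a
non-constant function. This suggests that the law of the tree should change,
but does not prove it, since the tree retains only part of the information in
the labels. We know of no earlier proof of non-invariance. In the other
direction, simulations have suggested an SLE description of the closely
related watershed lines \cite{watersheds}.

The methods of Section \ref{s.arms} are known, and we include proofs in order
to have the exact statements we need on $\Z^2$. Color switching is due to
Aizenman, Duplantier and Aharony \cite{ADA}, and its implementation on $\Z^2$
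by a half-step translation appears in \cite{ReevesSosoe}. The counting
argument for the half-plane two-arm exponent can be found in
\cite{LSWarm,Nolin}, and the comparison with critical percolation follows
Kesten \cite{Kesten}. The use of slightly supercritical circuits to bound
labels is standard in invasion percolation; see J\'arai \cite{Jarai}. The new
ingredients are the choice of the two events above and the strict gain in
Theorem \ref{t.main}.

\section{The discrete models}\label{s.discrete}

\subsection{Minimal spanning trees and minimax paths}\label{s.trees}

After applying a similarity, we may assume that
\begin{equation}\label{e.flat}
D\cap(-1,1)^2=(-1,1)\times(0,1).
\end{equation}
This rescales the mesh and may translate the lattice, which affects nothing
below.

Let $D_\delta$ be the union of those closed lattice squares in $\overline D$
that can be reached from the point $(0,1/2)$ through a chain of such squares,
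with consecutive squares sharing a side. Each edge $e$ has an independent
uniform label $U_e$. The {\bf free tree} is the minimal spanning tree of the
graph formed by the vertices and edges in $D_\delta$. The {\bf wired tree} is
the minimal spanning tree of the same graph with all vertices on
$\partial D_\delta$ identified. In the wired tree each vertex is joined to
$\partial D_\delta$ by a unique path, called its {\bf branch}.

We will use the usual duality between the two. Consider the graph whose
vertices are the squares of $D_\delta$, with two squares adjacent if they
share a side. The edges of this graph that do not cross the wired tree form
its minimal spanning tree for the labels $1-U_e$. We call this the {\bf dual
tree}.

An edge is {\bf $p$-open} if $U_e\le p$. A simple path $\gamma$ in a labeled
graph $G$ is {\bf minimax} in $G$ if the following holds for every $p$:
whenever two vertices of $\gamma$ are joined by a $p$-open path in $G$, the
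part of $\gamma$ between them is $p$-open.

\begin{proposition}\label{p.minimax}
Every path in the minimal spanning tree of $G$ is minimax in every subgraph of
$G$ that contains it.
\end{proposition}

\begin{proof}
Suppose that $u$ and $v$ are joined by a $p$-open path and that the tree path
between them contains an edge $e$ with $U_e>p$. Some edge of the open path
joins the two components left by removing $e$ from the tree. Exchanging it for
$e$ lowers the sum of the labels, a contradiction.
\end{proof}

\subsection{Near-critical percolation}\label{s.near}

Until Section \ref{s.symmetry} the mesh is $1$. Distances are measured in the
sup norm $|\cdot|$. The letters $c$ and $C$ denote positive constants that may
change from line to line.

Write $\PP_p$ for bond percolation on $\Z^2$ with parameter $p$. A dual path
is {\bf closed} if all the edges it crosses are closed. For $p<1/2$, the {\bf
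characteristic length} $L(p)$ is the least $n$ such that an $n\times2n$
rectangle is crossed in the short direction with probability at most a fixed,
sufficiently small constant. Set $L(1-p)=L(p)$. Let $\alpha(m,n)$ be the
$\PP_{1/2}$-probability that the annulus $\{m\le|z|\le n\}$ is crossed by four
arms that are alternately open and closed.

We quote the following results of Russo--Seymour--Welsh theory and Kesten's
scaling theory; see \cite{Kesten,Nolin,DMT}. They hold for some $\beta>0$,
uniformly in $p\in(1/2,3/4]$ and $s\in[1-p,p]$.

\begin{enumerate}
\item[(P1)] Fix $K$ and an aspect ratio. Under $\PP_s$, a rectangle of that
shape with sides at most $KL(p)$ is crossed the long way by an open path with
probability bounded below. The same holds for closed dual paths. In
particular, for $m\le n\le L(p)$, an open path crosses $\{m\le|z|\le n\}$
with probability at most $C(m/n)^\beta$.

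\item[(P2)] Under $\PP_{1-p}$, the probability that $[-n,n]^2$ contains an
open path of diameter at least $n/4$ is at most $Ce^{-cn/L(p)}$. The same
holds for closed dual paths under $\PP_p$.

\item[(P3)] For $m\le n$ we have $\alpha(1,m)\alpha(m,n)\asymp\alpha(1,n)$ and
$\alpha(m,n)\ge c(m/n)^{2-\beta}$. If also $n\le L(p)$, then the
$\PP_s$-probability of the four-arm event is at most $C\alpha(m,n)$.

\item[(P4)] We have $(p-1/2)\,L(p)^2\,\alpha(1,L(p))\asymp1$.
\end{enumerate}

By (P3),
\begin{equation}\label{e.growth}
m^2\alpha(1,m)\le C(m/n)^\beta\,n^2\alpha(1,n)\qquad(m\le n).
\end{equation}
Combined with (P4), this shows that the two one-sided limits of $L$ at any
point are within a bounded factor of each other. Since $L(p)\to\infty$ as
$p\downarrow1/2$, there is an $\ell_0$ such that
\begin{equation}\label{e.levels}
\text{for each $\ell\ge\ell_0$, some $p\in(1/2,3/4]$ satisfies }
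c\ell\le L(p)\le\ell.
\end{equation}
We also use the Harris and BK inequalities, and Reimer's inequality
\cite{Reimer}. The last states that the probability that two arbitrary events
occur disjointly is at most the product of their probabilities.

\subsection{Interfaces and exploration paths}\label{s.explore}

As in \cite[Section 7.2]{Sheffield}, we represent bond percolation by a
coloring of the tiling of the plane by squares and octagons. There is a black
square around each vertex of $\Z^2$ and a white square around each dual
vertex. There is an octagon around the midpoint of each edge, colored black
exactly when the edge is open. Open paths are then black curves and closed
dual paths are white curves. An {\bf interface} is a path along the edges of
the tiling with black faces on one side and white faces on the other.

Three faces meet at every vertex of the tiling. An interface can therefore be
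traced by an {\bf exploration path}, which examines the face ahead of it and
turns right or left according to its color. Given an initial part of this
path, the unexamined octagons are independent and have their original law.

Let $\Lambda_r=[-r,r]\times[0,r]$, and let $A(r,R)$ be the closed
half-annulus between $\Lambda_r$ and the outside of $\Lambda_R$. We use the
same symbols for the corresponding subgraphs of $\Z^2$, and round radii to
integers without comment. A {\bf crossing} of $A(r,R)$ is a path in it from
$\{|z|=r\}$ to $\{|z|=R\}$ that meets these sets only at its endpoints. An
{\bf arch} is a path in it from the negative real axis to the positive real
axis. Every crossing meets every arch.

\section{Two arms at the boundary}\label{s.arms}

Let $\M(r,R)$ be the event that $A(r,R)$ is crossed by a black curve and by a
white curve. Let $\B(r,R)$ be the event that it has two open crossings with no
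common vertex.

\subsection{Counting interfaces}

\begin{lemma}\label{l.mixed}
If $s\in[1-p,p]$ and $1\le r\le R\le L(p)$, then $\PP_s(\M(r,R))\le Cr/R$.
When $s=1/2$ this holds for all $1\le r\le R$.
\end{lemma}

\begin{proof}
We may assume $r\ge10$ and $R\ge100r$. On $\M(r,R)$, some interface crosses
$A(r,R)$. Call such a crossing {\bf anchored} if, within $A(2r,3r)$, its black
side is joined to the real axis by a black curve and its white side is joined
to the real axis by a white curve, with neither curve crossing it.

The event that a given path is an interface depends only on the faces adjacent
to it. Condition on this event and on which side is black. The remaining faces
on the two sides are independent. On the black side the conditioning only adds
black faces, and a black arch contains a black curve from the real axis to the
given path on that side. So by (P1) the black connection exists with
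conditional probability at least $c$. The same applies to the white side.

At most one crossing is anchored, since no other interface can cross the arch
formed by the two connections. Summing over paths, we obtain
$$\PP_s(\M(r,R))\le\mathbb E_s[\text{number of crossing interfaces}]
\le C\,\PP_s(\text{some crossing is anchored}).$$

Now consider the translates of $A(r,R)$ by the points $10rj$ with $j\in\Z$ and
$|10rj|\le R/4$. Let $Z$ be the number of them that contain an anchored
crossing. Each such translate gives a black curve and a white curve in the
upper half-plane that start on the real axis within $3r$ of its center and
leave $\Lambda_{3R/4}$. At least $Z/2$ of the black curves are separated from
one another in $\Lambda_{3R/4}$ by white ones, and so they give disjoint black
crossings of $A(R/2,3R/4)$. By (P1) and the BK inequality, $Z$ has a uniformly
exponential tail. There are at least $cR/r$ translates, so translation
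invariance finishes the proof.
\end{proof}

\subsection{Reversing colors beyond an exploration path}

\begin{lemma}\label{l.switch}
For $1\le r\le R$ we have $\PP_{1/2}(\B(r,R))\le Cr/R$.
\end{lemma}

\begin{proof}
Declare the inner boundary of $A(r,R)$ black and the positive real axis white,
and start an exploration path at the corner $(r,0)$. If there is an open
crossing, the exploration finds the one nearest the positive real axis, which
we call $\pi$. It examines only edges on $\pi$ or between $\pi$ and that axis.
Let $W$ be the set of vertices of $A(r,R)$ that lie strictly on the other side
of $\pi$. No edge of $\Z^2$ with an endpoint in $W$ has been examined. On
$\B(r,R)$, there is an open crossing all of whose vertices lie in $W$.

For an edge $e$, let $e'$ be the edge crossed by the dual edge
$e+(\frac12,\frac12)$. The map $e\mapsto e'$ is injective, and $e'$ shares an
endpoint with $e$. Let $e$ range over the edges with both endpoints in $W$.
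Given the exploration, the families
$$(1_{\{e\text{ open}\}})_e\qquad\text{and}\qquad(1_{\{e'\text{ closed}\}})_e$$
have the same law, since each consists of independent fair bits. The
conditional probability of an open crossing in $W$ therefore equals the
conditional probability that some crossing in $W$, translated by
$(\frac12,\frac12)$, is a closed dual path. In the latter case this dual path
and $\pi$ show that $\M(r+1,R-1)$ occurs. Now apply Lemma \ref{l.mixed}.
\end{proof}

\subsection{Moving off the critical point}

\begin{lemma}\label{l.continuity}
For each integer $\lambda\ge2$ there is a constant $C_\lambda$ such that, if
$p\in(1/2,3/4]$, $r\ge10$ and $\lambda r\le L(p)$, then
$$\PP_p(\B(r,\lambda r))\le\PP_{1/2}(\B(r,\lambda r))+C_\lambda\,(r/L(p))^\beta.$$
\end{lemma}

\begin{proof}
By Russo's formula, (P4) and \eqref{e.growth}, it suffices to show that for
$s\in[1/2,p]$,
\begin{equation}\label{e.pivotal}
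\sum_e\PP_s\bigl(e\text{ is pivotal for }\B(r,\lambda r)\bigr)
\le C_\lambda\,r^2\alpha(1,r).
\end{equation}

Suppose that $e$ is pivotal. With $e$ open there are disjoint open crossings
$\pi_1$ and $\pi_2$, one of which, say $\pi_1$, uses $e$. With $e$ closed,
Menger's theorem gives a vertex $y$ that lies on every open crossing. Thus $y$
is on $\pi_2$ and not on $\pi_1$. Closing $e$ and the edges at $y$ destroys all
crossings. Hence there is a dual arch $\pi^*$ that crosses only $e$, closed
edges and edges at $y$. It crosses $\pi_1$ at $e$ and nowhere else.

The half-annulus is a polygon with eight corners. Let $d$ be one plus the
distance from $e$ to its boundary, and let $d'$ be one plus the distance from
$e$ to the nearest corner, each truncated at $r/2$. Thus $d\le d'$. Let $m$ be
a power of two comparable to one plus the distance from $e$ to $y$.

First consider the edges within distance $d$ of $e$. The paths $\pi_1$ and
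$\pi^*$ give four alternating arms across every annulus around $e$ in this
region that avoids the edges at $y$. If $m$ is much smaller than $d$, then
$\pi_2$ gives an additional, disjoint open arm from distance $Cm$ to distance
$cd$. We take a union bound over $m$ and use independence, Reimer's
inequality, (P1) and (P3). The probability that these edges contain such a
pattern is at most
$$C\alpha(1,d)+C\sum_{m\le d}\alpha(1,m)\,\alpha(m,d)\,(m/d)^\beta\le C\alpha(1,d),$$
where the sum is over powers of two.

Next suppose $d'\ge100d$, and consider the half-annulus with radii $4d$ and
$d'/4$ centered at the boundary vertex nearest to $e$. Here the polygon
coincides with a half-plane. The paths $\pi_1$ and $\pi^*$ have diameter at
least $r$, so both cross this half-annulus. Split it at the scale of $y$ if
necessary, and apply Lemma \ref{l.mixed}, rotated, to each part. A union bound
over that scale shows that this pattern has probability at most
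$C(d/d')(1+\log(d'/d))$. It is independent of the first pattern. Therefore, in
all cases,
$$\PP_s(e\text{ is pivotal})\le C\alpha(1,d)\,\frac d{d'}\Bigl(1+\log\frac{d'}d\Bigr).$$

At most $C_\lambda dd'$ edges have these two distances in given dyadic ranges.
Summing over powers of two, we bound the left side of \eqref{e.pivotal} by
$$C_\lambda\sum_{d\le d'\le r}d^2\alpha(1,d)\Bigl(1+\log\frac{d'}d\Bigr)
\le C_\lambda\,r^2\alpha(1,r)\sum_{d\le r}(d/r)^\beta\Bigl(1+\log\frac rd\Bigr)^2,$$
using \eqref{e.growth}. The last sum is bounded.
\end{proof}

\begin{proposition}\label{p.twoarm}
For each $\eta\in(0,1)$ there is a constant $C_\eta$ such that
$$\PP_p(\B(r,R))\le C_\eta\,(r/R)^{1-\eta}$$
whenever $p\in(1/2,3/4]$ and $10\le r\le R\le L(p)$.
\end{proposition}

\begin{proof}
Let $C$ be the constant in Lemma \ref{l.switch}, and choose $\lambda$ so large
that $(C+1)/\lambda\le(2\lambda)^{-(1-\eta)}$. By Lemmas \ref{l.switch} and
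\ref{l.continuity}, there is a $c_\eta>0$ such that
$$\PP_p(\B(\rho,\lambda\rho))\le(2\lambda)^{-(1-\eta)}
\qquad\text{whenever }\rho\ge10\text{ and }\lambda\rho\le c_\eta L(p).$$
We may take $c_\eta\le1$. Apply this to each $\rho=(2\lambda)^jr$, $j\ge0$,
with $\lambda\rho\le c_\eta R$. The corresponding half-annuli are disjoint, so
the events are independent, and each is implied by $\B(r,R)$.
\end{proof}

\section{Minimax paths near the boundary}\label{s.main}

Let $\F(r,R)$ be the event that the labeled graph $\Lambda_R$ contains a
minimax path that meets $\Lambda_r$ and has both endpoints on $\{|z|=R\}$.

\begin{theorem}\label{t.main}
There are constants $\theta>0$, $C$ and $r_0$ such that
$$\PP(\F(r,R))\le C\,(r/R)^{1+\theta}\qquad(r_0\le r\le R).$$
\end{theorem}

The proof uses the labels at many levels. One level above $1/2$ shows that the
path is open. A separate level below $1/2$ at each scale provides shortcuts.

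\begin{proof}
Write $\epsilon=r/R$, which we may assume is small. Let $n$ be the largest
integer with $8^nr\le R$. For $0\le k<n$, put $\rho_k=8^kr$ and
$$I_k=A(\rho_k,2\rho_k),\qquad J_k=A(3\rho_k,6\rho_k).$$
These $2n$ half-annuli are pairwise disjoint and lie in $\Lambda_R$.

\medskip\noindent{\bf Subcritical levels.}
Let $K$ be a large constant and take $r_0\ge\max(K\ell_0,10)$. By
\eqref{e.levels} we can choose $q_k<1/2$ with
$$c\rho_k/K\le L(q_k)\le\rho_k/K.$$
Call $k$ {\bf good} if $I_k$ has no $q_k$-open crossing. By (P2), the
probability that $k$ is not good is at most $Ce^{-cK}$. Fix $K$ so that this is
at most $2^{-14}$. The events for different $k$ are independent, so the number
$G$ of good indices satisfies
\begin{equation}\label{e.good}
\PP(G<n/2)\le2^n\,2^{-7n}=8^{-2n}\le64\epsilon^2.
\end{equation}
Since $K$ is now fixed, (P1) gives a constant $c_1>0$ such that each $J_k$
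contains a $q_k$-open arch with probability at least $c_1$. Choose
$a\in(0,1]$ with $(1-c_1)^{1/2}\le8^{-a}$, so that
\begin{equation}\label{e.gain}
(1-c_1)^{n/2}\le8\epsilon^a.
\end{equation}

Let $\mathcal N$ be the event that there is no good $k$ for which $J_k$
contains a $q_k$-open arch. We claim that $\F(r,R)\subset\mathcal N$. Let
$\gamma$ be a path as in the definition of $\F(r,R)$, and let $w$ be one of its
vertices in $\Lambda_r$. If $J_k$ contains a $q_k$-open arch, then $\gamma$
meets the arch at a vertex before $w$ and at a vertex after $w$. By the minimax
property, the part of $\gamma$ between these vertices is $q_k$-open. This part
contains a crossing of $I_k$, so $k$ is not good. This proves the claim.

\medskip\noindent{\bf A supercritical level.}
Put $\eta=a/4$, and use \eqref{e.levels} to choose $p>1/2$ with
$$cR\epsilon^\eta\le L(p)\le R\epsilon^\eta.$$
For small $\epsilon$ we have $2r<L(p)\le R/2$. Let $\mathcal C$ be the event
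that $A(R/2,R)$ contains a $p$-open arch. By duality and (P2),
\begin{equation}\label{e.arch}
\PP(\mathcal C^c)\le C\exp(-c\epsilon^{-\eta}).
\end{equation}
Let $\B$ be the event that $\B(2r,L(p))$ holds for the $p$-open edges. By
Proposition \ref{p.twoarm},
\begin{equation}\label{e.B}
\PP(\B)\le C\epsilon^{(1-\eta)^2}\le C\epsilon^{1-2\eta}.
\end{equation}

On $\F(r,R)\cap\mathcal C$, the path $\gamma$ meets the $p$-open arch before
and after $w$, and it is $p$-open in between. Since $\gamma$ is simple, its
parts before and after $w$ contain two crossings of $A(2r,L(p))$ with no common
vertex. Thus
\begin{equation}\label{e.inclusion}
\F(r,R)\subset\mathcal C^c\cup\{G<n/2\}\cup\bigl(\B\cap\mathcal N\cap\{G\ge n/2\}\bigr).
\end{equation}

\medskip\noindent{\bf Combining the levels.}
Let $\mathcal G$ be the $\sigma$-algebra generated by the labels in
$\bigcup_kI_k$. It determines the set of good indices. Given $\mathcal G$, the
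remaining labels are independent and uniform. The event $\B$ is preserved when
these labels are lowered, and $\mathcal N$ is preserved when they are raised.
Harris's inequality and the disjointness of the $J_k$ give
$$\PP(\B\cap\mathcal N\mid\mathcal G)
\le\PP(\B\mid\mathcal G)\,\PP(\mathcal N\mid\mathcal G)
\le\PP(\B\mid\mathcal G)\,(1-c_1)^G.$$
Integrate this over $\{G\ge n/2\}$ and use
\eqref{e.good}--\eqref{e.inclusion}. We obtain
$$\PP(\F(r,R))\le C\exp(-c\epsilon^{-\eta})+64\epsilon^2+C\epsilon^{1+a-2\eta}.$$
The theorem follows with $\theta=a/2$.
\end{proof}

\section{Failure of conformal symmetry}\label{s.symmetry}

\subsection{Defining scaling limits}\label{s.limits}

We use Schramm's space of path ensembles \cite{Schramm}. Let $\mathcal K$ be
the space of non-empty compact subsets of $\overline D$, and let $\Omega$ be
the space of non-empty compact subsets of
$\overline D\times\overline D\times\mathcal K$. Both carry the Hausdorff metric
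and are compact.

The free tree is represented by the set of triples $(u,v,\gamma)$ in which
$\gamma$ is the tree path from the vertex $u$ to the vertex $v$. The wired tree
is represented by the set of triples in which $\gamma$ is the branch of $u$ and
$v$ is its endpoint on $\partial D_\delta$. A {\bf subsequential scaling limit}
is a limit in law in $\Omega$ along a sequence $\delta\to0$.

A conformal automorphism of $D$ extends to a homeomorphism of $\overline D$,
and so acts on $\Omega$. The event that an ensemble contains a triple from a
given closed set is closed in $\Omega$, and the corresponding event for an open
set is open.

For $x\in[-1/2,1/2]$, write $B(x,t)=\{z\in\overline D:|z-x|<t\}$, and write
$\overline B(x,t)$ for its closure.

\subsection{Two boundary estimates}

\begin{proposition}\label{p.upper}
Let $x\in[-1/2,1/2]$ and $0<s<t\le1/4$. As $\delta\to0$, the limit superior of
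the probability of each of the following events is at most $C(s/t)^{1+\theta}$.
\begin{enumerate}
\item Some path in the free tree meets $B(x,s)$ and has both endpoints outside
$B(x,t)$.
\item Some branch of the wired tree starts in $B(x,s)$ and ends outside
$B(x,t)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{e.flat}, the graph coincides with a lattice half-plane near
$\overline B(x,t)$. In the first case, Proposition \ref{p.minimax} shows that a
subpath of the given path realizes a translate of $\F(r,R)$, with
$r=s/\delta+O(1)$ and $R=t/\delta-O(1)$. So Theorem \ref{t.main} applies.

In the second case, let $u$ be the first vertex of the branch and $e$ its last
edge. Removing $e$ cuts off a subtree that contains $u$ and no boundary vertex.
The edges leaving this subtree are $e$ and the edges crossed by $\gamma^*$,
where $\gamma^*$ is the path in the dual tree between the two squares adjacent
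to $e$. The vertical lattice path from $u$ down to the boundary must use one of
these edges, and for small $\delta$ it does not use $e$. Thus $\gamma^*$ meets
$B(x,s+2\delta)$ and has both endpoints outside $B(x,t-2\delta)$. The dual tree
is a free minimal spanning tree for the uniform labels $1-U_e$, so the argument
for the first case applies to it.
\end{proof}

By a union bound over $O(1/s)$ values of $x$, it follows that in any scaling
limit of the free tree, almost surely no path touches the segment $[-1/2,1/2]$
except at its endpoints.

For a positive integer $N$, put $\epsilon=1/N$ and $x_i=-1/2+i\epsilon$ for
$0\le i\le N$.

\begin{proposition}\label{p.lower}
There are constants $h\in(0,1/10)$ and $c_2>0$ such that, for every $N$ and all
sufficiently small $\delta$, each of the following events has probability at
least $c_2$.
\begin{enumerate}
\item For some $i<N$, the path $\gamma_\delta(x_i,x_{i+1})$ in the free tree is
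not contained in $B(x_i,h)$.
\item For some $i<N$, a branch of the wired tree starts outside $B(x_i,h)$ and
ends in $\overline B(x_i,2\epsilon)$.
\end{enumerate}
\end{proposition}

\begin{proof}
In a tree, $\gamma_\delta(x_0,x_N)$ is contained in the union of the paths
$\gamma_\delta(x_i,x_{i+1})$. If the first event fails, this path therefore
stays below height $h$ on its way from $-1/2$ to $1/2$, and so it meets
$B(0,h)$. By Proposition \ref{p.upper} with $t=1/4$, we can fix $h$,
independently of $N$, so that this has probability at most $1/2$ for small
$\delta$.

For the second event, consider the $1/2$-open edges. With probability bounded
below, there is an open path in $B(0,1/5)$ from the boundary to a vertex $u$ of
height at least $1/8$, and there is also a closed dual arch in
$B(0,1/2)\setminus B(0,1/4)$. By Proposition \ref{p.minimax}, applied to the
wired graph, the branch of $u$ is then open. It cannot cross the arch, so it
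ends within distance $\delta$ of $[-1/2,1/2]$.
\end{proof}

\subsection{Interchanging near and far}

\begin{lemma}\label{l.swap}
There is a constant $M=M(D,h)$ with the following property. For all
sufficiently small $\epsilon$ and every $x\in[-1/2,1/2]$, there is a conformal
automorphism $f$ of $D$ such that
$$f\bigl(\overline B(x,2\epsilon)\bigr)\subset\overline D\setminus\overline B(x,1/4),
\qquad
f\bigl(\overline D\setminus B(x,h)\bigr)\subset B(x,M^4\epsilon).$$
\end{lemma}

\begin{proof}
Let $\psi$ map $D$ conformally onto the upper half-plane, sending a boundary
point outside $[-1,1]$ to infinity. It extends to a homeomorphism of the
closures in the sphere. By Schwarz reflection, it also extends conformally
across $(-1,1)$. Put $\psi_x=\psi-\psi(x)$, and let $\|\cdot\|$ denote the
complex modulus. By compactness there is an $M$ such that, for all
$x\in[-1/2,1/2]$ and all small $\epsilon$ and $t$,
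\begin{gather*}
\|\psi_x\|\le M\epsilon\ \text{ on }\overline B(x,2\epsilon),\qquad
\|\psi_x\|<M\ \text{ on }\overline B(x,1/4),\\
\|\psi_x\|\ge1/M\ \text{ outside }B(x,h),\qquad
\{\|\psi_x\|\le t\}\subset B(x,Mt).
\end{gather*}
Define $f$ by $\psi_x\circ f=-M^2\epsilon/\psi_x$. Then
$\|\psi_x\circ f\|\ge M$ on $\overline B(x,2\epsilon)$, and
$\|\psi_x\circ f\|\le M^3\epsilon$ outside $B(x,h)$. The two inclusions follow.
\end{proof}

Let $f_i$ be the automorphism given by Lemma \ref{l.swap} for $x=x_i$.

\begin{proof}[Proof of Theorem \ref{t.tree}]
Suppose that $\T$ is a subsequential limit whose law is invariant under all
conformal automorphisms of $D$.

In the free case, let $E_i$ be the event that the ensemble contains a triple
$(u,v,\gamma)$ with $u,v\in\overline B(x_i,2\epsilon)$ and
$\gamma\not\subset B(x_i,h)$. Let $O_i$ be the event that it contains a triple
with $u,v\notin\overline B(x_i,1/4)$ and
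$\gamma\cap B(x_i,M^4\epsilon)\ne\emptyset$.

In the wired case, let $E_i$ require a triple with
$v\in\overline B(x_i,2\epsilon)$ and $u\notin B(x_i,h)$. Let $O_i$ require a
triple with $v\notin\overline B(x_i,1/4)$ and $u\in B(x_i,M^4\epsilon)$.

In both cases $E_i$ is closed and $O_i$ is open. The portmanteau theorem and
Propositions \ref{p.lower} and \ref{p.upper} give
$$\PP\Bigl(\T\in\bigcup_{i<N}E_i\Bigr)\ge c_2,\qquad
\PP(\T\in O_i)\le C\epsilon^{1+\theta},$$
with $C$ independent of $i$ and $N$. By Lemma \ref{l.swap}, $\T\in E_i$ implies
$f_i(\T)\in O_i$. Invariance now yields
$$c_2\le\sum_{i<N}\PP\bigl(f_i(\T)\in O_i\bigr)=\sum_{i<N}\PP(\T\in O_i)
\le CN^{-\theta},$$
which is false for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.path}]
The condition $\gamma\not\subset B(x_i,h)$ is closed in $\mathcal K$. So
Proposition \ref{p.lower} gives
$$\sum_{i<N}\mu_{x_i,x_{i+1}}\bigl(\gamma\not\subset B(x_i,h)\bigr)\ge c_2.$$
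If the conclusion of the theorem failed, then by Lemma \ref{l.swap} the $i$th
term would be at most
$$\mu_{f_i(x_i),f_i(x_{i+1})}\bigl(\gamma\cap B(x_i,M^4\epsilon)\ne\emptyset\bigr).$$
This is the probability of an open set, and both $f_i(x_i)$ and $f_i(x_{i+1})$
lie outside $\overline B(x_i,1/4)$. By Proposition \ref{p.upper} it is at most
$C\epsilon^{1+\theta}$. We again obtain $c_2\le CN^{-\theta}$ for all large
$N$, a contradiction.
\end{proof}

\subsection{The triangular lattice}\label{s.other}

In the model of \cite{GPS}, the independent labels sit on the sites of the
triangular lattice. Each edge receives the larger label of its two endpoints,
and ties are broken by a fixed rule. Call a site $p$-open if its label is at
most $p$. Then Proposition \ref{p.minimax} holds for every tie-breaking rule,
and (P1)--(P4) hold for site percolation \cite{Nolin}.

The proofs for the free tree carry over, with hexagons in place of the tiling
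of Section \ref{s.explore} and lattice parallelograms in place of rectangles.
In Lemma \ref{l.switch} one reverses the colors of the unexamined hexagons, and
no translation is needed. In Lemma \ref{l.continuity} the pivotal edge becomes
a pivotal site, and $\pi^*$ is a path of sites that is white except at that
site and at $y$. The rest of the argument is unchanged.

\section{Open problems}\label{s.open}

The limit constructed in \cite{GPS} is also defined in the whole plane, where
it is invariant under similarities. The only remaining symmetry to test is
inversion. At a boundary point, the two arms forced by the minimax property
have exactly the exponent produced by the pigeonhole argument, so any strict
gain is enough. We do not know a pair of events with this property at an
interior point.

\begin{problem}
Show that the scaling limit of the minimal spanning tree in the whole plane is
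not invariant under $z\mapsto1/z$.
\end{problem}

The constant $\theta$ in Theorem \ref{t.main} comes from crossing estimates and
is surely far from optimal.

\begin{problem}
Is there an exponent $\zeta$ such that $\PP(\F(r,R))=(r/R)^{\zeta+o(1)}$? If
so, what is its value?
\end{problem}

\begin{problem}
Let $f$ be a conformal map between two Jordan domains that carries a scaling
limit of the free minimal spanning tree in the first to such a limit in the
second. Must $f$ be a similarity?
\end{problem}

\begin{thebibliography}{99}

\bibitem{ABNW}
M.~Aizenman, A.~Burchard, C.~M. Newman, and D.~B. Wilson.
Scaling limits for minimal and random spanning trees in two dimensions.
{\em Random Structures Algorithms}, 15:319--367, 1999.

\bibitem{ADA}
M.~Aizenman, B.~Duplantier, and A.~Aharony.
Path-crossing exponents and the external perimeter in 2D percolation.
{\em Phys. Rev. Lett.}, 83:1359--1362, 1999.

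\bibitem{CFN}
F.~Camia, L.~R.~G. Fontes, and C.~M. Newman.
Two-dimensional scaling limits via marked nonsimple loops.
{\em Bull. Braz. Math. Soc.}, 37:537--559, 2006.

\bibitem{watersheds}
E.~Daryaei, N.~A.~M. Ara\'ujo, K.~J. Schrenk, S.~Rouhani, and H.~J. Herrmann.
Watersheds are Schramm-Loewner evolution curves.
{\em Phys. Rev. Lett.}, 109:218701, 2012.

\bibitem{DMT}
H.~Duminil-Copin, I.~Manolescu, and V.~Tassion.
Near critical scaling relations for planar Bernoulli percolation without
differential inequalities. Preprint, 2021.

\bibitem{GPS}
C.~Garban, G.~Pete, and O.~Schramm.
The scaling limits of the minimal spanning tree and invasion percolation in
the plane. {\em Ann. Probab.}, 46:3501--3557, 2018.

\bibitem{Jarai}
A.~A. J\'arai.
Invasion percolation and the incipient infinite cluster in 2D.
{\em Comm. Math. Phys.}, 236:311--334, 2003.

\bibitem{Kesten}
H.~Kesten.
Scaling relations for 2D-percolation.
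{\em Comm. Math. Phys.}, 109:109--156, 1987.

\bibitem{LSWarm}
G.~F. Lawler, O.~Schramm, and W.~Werner.
One-arm exponent for critical 2D percolation.
{\em Electron. J. Probab.}, 7, paper 2, 2002.

\bibitem{LSWUST}
G.~F. Lawler, O.~Schramm, and W.~Werner.
Conformal invariance of planar loop-erased random walks and uniform spanning
trees. {\em Ann. Probab.}, 32:939--995, 2004.

\bibitem{Nolin}
P.~Nolin.
Near-critical percolation in two dimensions.
{\em Electron. J. Probab.}, 13:1562--1623, 2008.

\bibitem{ReevesSosoe}
L.~Reeves and P.~Sosoe.
Equivalence of polychromatic arm probabilities on the square lattice.
Preprint, 2020.

\bibitem{Reimer}
D.~Reimer.
Proof of the van den Berg--Kesten conjecture.
{\em Combin. Probab. Comput.}, 9:27--32, 2000.

\bibitem{Schramm}
O.~Schramm.
Scaling limits of loop-erased random walks and uniform spanning trees.
{\em Israel J. Math.}, 118:221--288, 2000.

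\bibitem{Sheffield}
S.~Sheffield.
Exploration trees and conformal loop ensembles.
{\em Duke Math. J.}, 147:79--129, 2009.

\bibitem{Wilson}
D.~B. Wilson.
Red-green-blue model.
{\em Phys. Rev. E}, 69:037105, 2004.

\end{thebibliography}
\end{document}
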